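\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\RR}{\mathcal R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Leb}{\operatorname{Leb}}
\begin{document}

\title{Measure Rigidity on Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be the monodromy group of a non-isotrivial algebraic family of closed Riemann surfaces of genus at least three, and let $K$ be a compact, simple, simply connected Lie group. Then $\Gamma$ acts on the smooth part of the moduli space of flat $K$-connections. We show that, off a proper analytic subset, the only ergodic invariant probability measures are the symplectic measure and the measures on finite orbits. The main step is a theorem about arbitrary countable groups of diffeomorphisms in dimension at least two: an ergodic quasi-invariant measure is atomic, is absolutely continuous, or carries an equivariant random tangent subspace.
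\end{abstract}
\maketitle

\section{Introduction}
Let $S$ be a compact oriented surface of negative Euler characteristic, with genus $g$ and $m\ge 0$ boundary circles. Let $K$ be a compact connected semisimple Lie group, and prescribe a conjugacy class of $K$ for each boundary circle. The flat $K$-connections with these boundary holonomies form a subset of
$$
\Hom(\pi_1(S),K)/K .
$$
The classes $[\rho]$ in this subset for which the centralizer of $\rho$ is the center of $K$ form a real analytic symplectic manifold of finite volume \cite{Go,Hu}. We fix a connected component $(\M,\omega)$ of positive dimension and write $\mu$ for its normalized symplectic measure.

The mapping class group is ergodic with respect to $\mu$ when $K=\SU(2)$, by Goldman \cite{Go}, and when $g\ge2$, by Pickrell and Xia \cite{PiX}. Ergodicity says nothing about what happens inside a null set. The following result of Previte and Xia does.

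\begin{thm}[Previte, Xia \cite{PX1,PX2}]\label{thm:px}
If $K=\SU(2)$ and $g\ge1$, then every representation with dense image has a dense mapping class group orbit.
\end{thm}

Orbit closures and invariant measures have since been classified in several related settings \cite{GT,CDM1,CDM2,BM}. These classifications, like Theorem~\ref{thm:px}, use Dehn twists or their analogues in $\operatorname{Aut}(F_n)$, which act by rotations along the fibers of explicit fibrations. We consider a class of groups in which no twists are assumed.

\begin{defin}
Let $B$ be a smooth connected complex algebraic curve carrying a family of compact Riemann surfaces of genus $g$ with $m$ marked points. The monodromy group $\Gamma$ of the family is the image of $\pi_1(B)$ in the mapping class group.
\end{defin}

By the Lefschetz theorem, smooth quasi-projective bases of higher dimension give no further groups. Examples include the torsion-free subgroups of finite index in the mapping class group, and the monodromy groups of Lefschetz pencils, of Teichm\"uller curves and of Kodaira fibrations. In the last case $B$ is compact, and there are no singular fibers to supply twists. After passing to a finite cover of $B$, we assume that $\Gamma$ preserves $\M$.

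Katzarkov, Pantev and Simpson \cite{KPS} began the study of these actions on complex character varieties. Banerjee \cite{Ba} proved that $\mu$ is ergodic for sufficiently ample Lefschetz pencils, and \cite{FGLM2} computes Lyapunov spectra at certain fixed points over two Teichm\"uller curves. Filip's survey \cite{Fi2} discusses these ``algebro-geometric'' subgroups in the context of measure rigidity. Some hypothesis on the subgroup is needed, since a single pseudo-Anosov class need not even be ergodic \cite{FGLM1}.

Each point $t$ of the universal cover of $B$ is a complex structure on the surface. Its Hodge star operator is a complex structure $J_t$ on the tangent bundle of $\M$.

\begin{defin}
For $x\in\M$, let $\A_x\subset\End(T_x\M)$ be the algebra of endomorphisms that commute with $J_t$ for all $t$. The exceptional set is
$$
\E=\{x\in\M:\A_x\neq\R\}.
$$
\end{defin}

The set $\E$ is closed, real analytic and $\Gamma$-invariant. Our main result classifies the invariant measures on its complement.

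\begin{thm}\label{thm:main}
Let $\Gamma$ be the monodromy group of an algebraic family.
\begin{enumerate}
\item Every ergodic $\Gamma$-invariant probability measure on $\M\setminus\E$ is either $\mu$ or the uniform measure on a finite orbit.
\item Suppose that $S$ is closed of genus $g\ge3$, that $K$ is simple and simply connected, and that the family is not isotrivial. Then $\E$ is a proper analytic subset of $\M$.
\end{enumerate}
\end{thm}

Thus, under the hypotheses of (2), $\mu$ is the only invariant probability measure that vanishes on proper analytic subsets. An exceptional set cannot be avoided: the representations into $\operatorname{SO}(3)\subset\SU(3)$, for example, carry an invariant measure of their own.

\begin{cor}\label{cor:finite}
Any vague limit of the uniform measures on a sequence of distinct finite $\Gamma$-orbits restricts on $\M\setminus\E$ to a multiple of $\mu$.
\end{cor}

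The difficulty in Theorem~\ref{thm:main} is to exclude singular measures without atoms. We do this by a general theorem. For a vector space $V$, let $\Gr(V)$ be the compact space of subspaces different from $0$ and $V$.

\begin{thm}\label{thm:general}
Let $\Gamma$ be a countable group of $C^\infty$ diffeomorphisms of a manifold $N$ of dimension $n\ge2$. Let $\nu$ be a probability measure whose class is $\Gamma$-invariant and ergodic. Then at least one of the following holds.
\begin{enumerate}
\item The measure $\nu$ is carried by a single orbit.
\item The measure $\nu$ is absolutely continuous.
\item There is a measurable family of probability measures $\lambda_x$ on $\Gr(T_xN)$ such that
$$
\lambda_{\gamma x}=(D_x\gamma)_*\lambda_x
$$
for all $\gamma\in\Gamma$ and $\nu$-almost all $x$.
\end{enumerate}
\end{thm}

The closest earlier results are those of Brown and Rodriguez Hertz \cite{BR} for hyperbolic stationary measures on surfaces, and of Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR} in higher dimensions, under expansion or non-integrability hypotheses. They use stable manifolds and the exponential drift of Benoist and Quint \cite{BQ}. They also give conditions under which stationary measures are invariant, a question we do not address. Theorem~\ref{thm:general} involves no random walk and no hypothesis on Lyapunov exponents. For a Zariski dense subgroup of $\operatorname{SL}(n,\mathbb Z)$ acting on the torus, it recovers the classification of invariant measures in \cite{BFLM,BQ}.

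The proof of Theorem~\ref{thm:general} occupies Sections 3--5. We smooth $\nu$ with a Gaussian kernel and average the resulting entropy over all small scales. The key fact is that this average is a \emph{convex} function of the shape of the Gaussian. Unless (3) holds, convexity forces $\nu$ to look like a point mass or like Lebesgue measure at almost all scales, and each of these possibilities leads back to (3). The averaging of blow-ups over scales is taken from Hochman \cite{Ho1}, and the alternative between atomic and uniform scales is in the spirit of his inverse theorem \cite{Ho2}. The entropy calculation is related to the heat flow proofs of the Brascamp--Lieb inequalities \cite{BCCT}. Hodge theory enters in Section~2, where it rules out (3) off $\E$, and in Section~6, where it shows that $\E\neq\M$.

We do not classify the measures on $\E$, and we prove nothing about individual orbits. Theorem~\ref{thm:main} is the top-dimensional case of the measure-theoretic half of the following expected analogue of Ratner's theorems.

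\begin{conjecture}
For the monodromy group of an algebraic family, every orbit closure in $\M$ is semi-algebraic, and every ergodic invariant probability measure is absolutely continuous on its support.
\end{conjecture}

\section{The Hodge Metrics}
Removing points from $B$ changes neither $\Gamma$ nor $\E$, so we assume that $B$ is a hyperbolic surface of finite area, with universal cover the unit disc $\D$. We identify $T\M$ with $T^*\M$ by means of $\omega$. The cotangent space at $x=[\rho]$ is the first parabolic cohomology group of the adjoint local system of $\rho$. We use three standard facts from Hodge theory with unitary coefficients \cite{Zu}.
\begin{itemize}
\item The structure $J_t$ is compatible with $\omega$, and so defines a Riemannian metric $\langle\ ,\ \rangle_t$. It is real analytic in $(t,x)$.
\item An element $\gamma\in\pi_1(B)$ carries $J_t$ to $J_{\gamma t}$.
\item For fixed $x$, the space $H_t\subset T_x^*\M\otimes\C$ of forms of type $(1,0)$ is holomorphic in $t$.
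\end{itemize}
The set $\E$ is defined by the vanishing of minors of the linear system $[P,J_t]=0$, $t\in\D$, so it is analytic.

Move any given point of $\D$ to $0$, and extend $\langle\ ,\ \rangle_0$ bilinearly over $\C$. Then $H_t$ is the graph of a symmetric contraction $Z_t:H_0\to\overline{H}_0$ which is holomorphic in $t$. Extend $Z_t$ by zero on $\overline H_0$ and put $R_t=Z_t+\overline Z_t$. This real operator is symmetric and anticommutes with $J_0$, and
\begin{equation}\label{eq:metric}
\begin{aligned}
J_t&=(1+R_t)J_0(1+R_t)^{-1},\\
\langle u,v\rangle_t&=\langle(1-R_t)(1+R_t)^{-1}u,v\rangle_0 .
\end{aligned}
\end{equation}
By the Schwarz lemma $\|Z_t\|\le|t|$. Hence the $t$-derivatives of (\ref{eq:metric}) near $0$ are bounded uniformly in $x$ and in the choice of origin.

Let $\theta=\partial_tZ_t|_{t=0}$. We call the real operators $A=a\theta+\bar a\bar\theta$, $a\in\C$, the \emph{Higgs operators} at the given point of $\D$. If $A$ is one, so is $J_0A$. The derivatives of the metric and of $J_t$ in the direction $a$ are $-2\langle A\cdot,\cdot\rangle_0$ and $-2J_0A$.

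\begin{prop}\label{prop:irred}
If $x\notin\E$, then no subspace $E\in\Gr(T_x\M)$ is preserved by the Higgs operators at all points of $\D$.
\end{prop}
\begin{proof}
Suppose that $E$ is preserved, and let $P$ be the orthogonal projection onto $E$ for $\langle\ ,\ \rangle_t$. It commutes with the Higgs operators at $t$, which are symmetric. So $E$ and $E^\perp$ remain orthogonal to first order, and $P$ is independent of $t$. As $P$ commutes with the derivatives of $J_t$, the symmetric operator $P'=[P,J_t]$ is also independent of $t$. It is non-zero, because $P\notin\A_x$. It anticommutes with each $J_t$, so $P'^2$ is a non-zero element of $\A_x=\R$, and $P'$ is invertible. But $P'A=[P,J_tA]=0$ for each Higgs operator $A$ at $t$. Hence all Higgs operators vanish, and $J_t$ is a constant element of $\A_x$. This is a contradiction.
\end{proof}

The next argument follows those of Forni \cite{Fo} and Filip \cite{Fi1} for the Kontsevich--Zorich cocycle.

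\begin{prop}\label{prop:grass}
Every $\Gamma$-invariant finite measure $\hat\nu$ on the bundle $\Gr(T\M)$ projects to a measure carried by $\E$.
\end{prop}
\begin{proof}
For $E\in\Gr(T_x\M)$, let $F_E(t)$ be the logarithm of the determinant of $\langle\ ,\ \rangle_t|_E$ with respect to $\langle\ ,\ \rangle_0|_E$. If $P$ is the orthogonal projection onto $E$ at $t=0$, then (\ref{eq:metric}) gives
$$
F_E(t)=-2\tr(PR_t)+2\|(1-P)R_tP\|^2+O(|t|^3).
$$
Here and below matrices have the Hilbert--Schmidt norm. The first term is harmonic, and a change of origin alters $F_E$ by a constant. So $F_E$ is subharmonic, and its Laplacian vanishes at $t$ only if the Higgs operators at $t$ preserve $E$.

Let $F=\int F_E\,d\hat\nu$. Since $\hat\nu$ is invariant, $dF$ descends to $B$, where it is bounded for the hyperbolic metric. The cusps of $B$ are cut off by arbitrarily short curves, so Stokes' theorem gives $\int_B\Delta F=0$. Therefore $F_E$ is harmonic for almost every $E$, and Proposition~\ref{prop:irred} applies.
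\end{proof}

\begin{prop}\label{prop:density}
If $\E\ne\M$, then every bounded measurable $\Gamma$-invariant function $f$ is constant $\mu$-almost everywhere.
\end{prop}
\begin{proof}
We may take $f$ real. Let $\mathcal H$ be the completion of $C_c^\infty(\M)$ for any one of the equivalent inner products
$$
Q_t(u,v)=\int\big(\langle du,dv\rangle_t+uv\big)\,d\mu .
$$
Define $u_t\in\mathcal H$ by $Q_t(u_t,v)=\int fv\,d\mu$ for all $v\in\mathcal H$. The function $\Phi(t)=Q_t(u_t,u_t)$ is smooth and non-negative, and it descends to $B$. We compute its Laplacian at $0$, using $L^2$ norms and extending $Q_t$ bilinearly.

Put $u=u_0$ and $w=\partial_tu_t|_0$. By (\ref{eq:metric}),
$$
(\partial_tQ)(u,v)=-2\int\langle\theta\,du,dv\rangle_0\,d\mu,\qquad
(\partial_t\partial_{\bar t}Q)(u,u)=4\|\theta\,du\|^2 .
$$
Differentiating the equation for $u_t$ gives $Q_0(w,v)=-(\partial_tQ)(u,v)$. The form $\theta\,du$ has type $(0,1)$, so the real number $e=Q_0(w,\bar w)$ is twice the Hermitian product of $\theta\,du$ and $\bar\partial w$. The Poisson bracket $\{w,\bar w\}$ has integral zero, which says that $\|\partial w\|=\|\bar\partial w\|$. Hence also $e=2\|\bar\partial w\|^2+\|w\|^2$. From $\partial_t\Phi=-(\partial_tQ)(u_t,u_t)$ we obtain
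$$
\partial_t\partial_{\bar t}\Phi=-4\|\theta\,du\|^2+2e=-4\|\theta\,du-\bar\partial w\|^2-2\|w\|^2 .
$$

A non-negative superharmonic function on an algebraic curve is constant. So $w=0$ and $\theta\,du=0$ at every point of $\D$. Thus $u_t=u$ for all $t$, and at almost every $x$ all Higgs operators annihilate $du$. Since $\mu(\E)=0$, Proposition~\ref{prop:irred} gives $du=0$. Hence $u$ is constant, and its defining equation gives $f=u$.
\end{proof}

\section{Tangent Measures}
In Sections 3--5, $N$, $\Gamma$ and $\nu$ are as in Theorem~\ref{thm:general}.

Let $w(z)=(1+|z|)^{-n-2}$ on $\R^n$. Let $\RR=\RR(\R^n)$ be the set of measures $\eta$ with $0<\int w\,d\eta<\infty$, taken up to positive scalars. We give it the weak topology of the probability measures $w\eta/\int w\,d\eta$. It is a Polish space on which $\operatorname{GL}(n,\R)$ acts continuously, so $\RR(V)$ is defined for every $n$-dimensional vector space $V$. It contains the point mass $\delta_0$ and Lebesgue measure $\Leb$.

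Let $\sigma$ be a finite measure with compact support in $\R^n$. Let $\eta_{x,s}\in\RR$ be its image under $y\mapsto e^s(y-x)$. For $L>0$, let $P^L$ be the image of $\sigma\otimes L^{-1}ds|_{[0,L]}$ under
$$
(x,s)\longmapsto(x,\eta_{x,s}).
$$
Summing over a grid of cubes of diameter $r/2$ gives, for $R\ge1$,
\begin{equation}\label{eq:doubling}
\int\frac{\sigma(B(x,Rr))}{\sigma(B(x,r))}\,d\sigma(x)\le c_nR^n\sigma(\R^n).
\end{equation}
Taking $R=2^k$ and summing, we see that the first moment of the normalization of $w\eta_{x,s}$ has $\sigma$-integral bounded independently of $s$. Hence the measures $P^L$ are tight. Along some sequence $L_j\to\infty$ they converge to a measure
$$
\int\delta_x\otimes P_x\,d\sigma(x),
$$
where each $P_x$ is a probability measure on $\RR$.

\begin{prop}\label{prop:natural}
The following hold almost everywhere, for the same sequence $L_j$.
\begin{enumerate}
\item The measure $P_x$ is invariant under dilations.
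\item Replacing $\sigma$ by $f\sigma$, where $0\le f\in L^1(\sigma)$, does not change $P_x$.
\item If $\phi$ is a diffeomorphism defined near the support of $\sigma$, then the measure attached to $\phi_*\sigma$ at $\phi(x)$ is $(D_x\phi)_*P_x$.
\end{enumerate}
\end{prop}
\begin{proof}
A dilation shifts $s$ by a constant, which proves (1). By (\ref{eq:doubling}), applied to each of the measures concerned, the part of a blow-up outside a large ball is uniformly negligible in probability. So it suffices to compare blow-ups on a fixed ball. For (2), the differentiation theorem gives
$$
\int_{B(x,r)}|f-f(x)|\,d\sigma=o\big(\sigma(B(x,r))\big)
$$
almost everywhere. Thus the blow-ups of $\sigma$ and $f\sigma$ are asymptotic where $f(x)>0$. All $P^L$ have first marginal $\sigma$, so they still converge after multiplication by $f(x)$. For (3), the maps $z\mapsto e^s(\phi(x+e^{-s}z)-\phi(x))$ converge to $D_x\phi$ uniformly on bounded sets.
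\end{proof}

Apply this to the restrictions of $\nu$ to countably many closed coordinate balls whose interiors cover $N$, and choose $L_j$ by a diagonal argument. By (2) and (3) we obtain probability measures $P_x$ on $\RR(T_xN)$ with
\begin{equation}\label{eq:equiv}
P_{\gamma x}=(D_x\gamma)_*P_x
\end{equation}
for all $\gamma\in\Gamma$ and almost all $x$. Any other local construction with properties (2) and (3) patches to an equivariant family in the same way.

\section{Convexity of the Entropy}
For $\eta\in\RR$ and $y\in\R^n$, let
$$
\Lambda_\eta(y)=\log\int e^{y\cdot z-|z|^2/2}\,d\eta(z),\qquad C(\eta,y)=\nabla^2\Lambda_\eta(y).
$$
The matrix $C(\eta,y)$ is the covariance of the probability measure proportional to $e^{-|z-y|^2/2}d\eta(z)$. It is continuous in $(\eta,y)$. Let $\zeta$ be a standard Gaussian vector. For an isomorphism $T:T_xN\to\R^n$ and a symmetric matrix $A$, put
$$
m_x(T)=\int\EE\,C(T\eta,\zeta)\,dP_x(\eta),\qquad
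b_x(T,A)=\int\EE\,\big\|[A,C(T\eta,\zeta)]\big\|^2dP_x(\eta).
$$

Let $\mathcal S_x$ be the space of inner products on $T_xN$ up to scale. It is a symmetric space of non-positive curvature, and its geodesics are the curves
\begin{equation}\label{eq:geod}
\tau\longmapsto T^{\top}e^{2\tau A}T,\qquad A=A^\top,\quad\tr A=0.
\end{equation}

\begin{prop}\label{prop:convex}
For almost every $x$, the functions $m_x$ and $b_x$ are finite and continuous, and there is a function $\Psi_x$ on $\mathcal S_x$ whose first and second derivatives along (\ref{eq:geod}) are
$$
\tr\big(A\,m_x(e^{\tau A}T)\big)\qquad\mbox{and}\qquad b_x(e^{\tau A}T,A).
$$
In particular, $\Psi_x$ is convex, and the family $\Psi_x$ is $\Gamma$-equivariant up to additive constants.
\end{prop}
\begin{proof}
Let $X$ be a bounded random vector in $\R^n$, independent of $\zeta$. Let $h(T)$ be the differential entropy of $TX+\zeta$, and let $C$ be the conditional covariance of $TX$ given $TX+\zeta$. This is also the conditional covariance of $\zeta$, so
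\begin{equation}\label{eq:moments}
\EE\|C\|^p\le\EE|\zeta|^{2p}\qquad(p\ge1).
\end{equation}
Along the curve $e^{\tau A}T$, for any symmetric $A$, we have
\begin{equation}\label{eq:deriv}
\frac{dh}{d\tau}=\EE\tr(AC),\qquad\frac{d}{d\tau}\EE C=\EE\,(AC+CA-2CAC).
\end{equation}

These formulas are known \cite{PP}, and we recall their proof. Put $G=e^{-2\tau A}$, let $p$ be the density of $TX+G^{1/2}\zeta$, and let $H=-\nabla^2\log p$. Then
$$
h(e^{\tau A}T)=\tau\tr A-\int p\log p,\qquad C=1-G^{1/2}HG^{1/2}.
$$
The density satisfies $\dot p=\mathcal Lp$, where $\mathcal L=\frac12\tr(\dot G\nabla^2)$. So the derivative of $-\int p\log p$ is $\frac12\EE\tr(\dot GH)$. For a fixed vector $v$ we have $v\cdot(\EE H)v=\int(\partial_vp)^2/p$ and
$$
(\partial_\tau-\mathcal L)\frac{(\partial_vp)^2}{p}=-p\;Hv\cdot\dot GHv .
$$
Integration gives $\frac d{d\tau}\EE H=-\EE(H\dot GH)$. At $\tau=0$ we have $\dot G=-2A$, and (\ref{eq:deriv}) follows.

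Now replace $T$ by $e^sT$. The case $A=1$ of (\ref{eq:deriv}) reads $\partial_s\EE C=2\EE(C-C^2)$. Since $\|[A,C]\|^2=2\tr(A^2C^2)-2\tr(ACAC)$, we obtain the basic identity
\begin{equation}\label{eq:basic}
\frac{\partial^2}{\partial\tau^2}h(e^se^{\tau A}T)=\EE\big\|[A,C]\big\|^2+\frac{\partial}{\partial s}\EE\tr(A^2C).
\end{equation}
By (\ref{eq:moments}), the average of the last term over $s\in[0,L]$ is $O(1/L)$.

Let $D$ be a Borel set of positive measure in one of the coordinate balls, and let $X$ have law $\nu|_D/\nu(D)$. For the matrix $e^sT$ we have $C=C(T\eta_{X,s},\zeta)$. By Proposition~\ref{prop:natural}(2) and the uniform integrability given by (\ref{eq:moments}), the averages over $s\in[0,L_j]$ of $\EE C$ and of $\EE\|[A,C]\|^2$ converge to the averages over $x\in D$ of $m_x(T)$ and of $b_x(T,A)$. Since $D$ is arbitrary, (\ref{eq:moments}) also gives
$$
\int\EE\|C(T\eta,\zeta)\|^4dP_x(\eta)\le\EE|\zeta|^8
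$$
for almost every $x$. This holds first for a countable dense set of $T$, and then for all $T$ by Fatou's lemma. So $m_x$ and $b_x$ are finite and continuous.

Integrate (\ref{eq:basic}) in $\tau$, average over $s$ and let $j\to\infty$. Again because $D$ is arbitrary,
$$
\tr\big(A\,m_x(e^AT)\big)-\tr\big(A\,m_x(T)\big)=\int_0^1b_x(e^{\tau A}T,A)\,d\tau
$$
for almost every $x$, and by continuity for all $(T,A)$ simultaneously.

The matrix $m_x(T)$ is conjugated when $T$ is composed with an orthogonal matrix. By Proposition~\ref{prop:natural}(1), it is unchanged when $T$ is rescaled. So $\tr(A\,m_x(T))$ defines a continuous $1$-form on $\mathcal S_x$. By (\ref{eq:deriv}), the average of this form over any $D$ is a bounded pointwise limit of exact forms. For almost every $x$, its integral therefore vanishes on a countable dense set of closed polygons, and so it has a primitive $\Psi_x$. The form depends only on $P_x$, so equivariance follows from (\ref{eq:equiv}).
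\end{proof}

\begin{prop}\label{prop:flat}
Suppose that alternative (3) of Theorem~\ref{thm:general} fails. Then $P_x$ is carried by $\{\delta_0,\Leb\}$ for almost every $x$.
\end{prop}
\begin{proof}
The objects below are measurable in $x$ by the standard selection theorems. By ergodicity, each case that we distinguish occurs almost everywhere or almost nowhere.

Suppose first that $\Psi_x$ has no minimum. Choose a Riemannian metric on $N$, giving base points $p_x\in\mathcal S_x$. Let $q_k(x)$ be the unique minimizer of
$$
\Psi_x+\tfrac1k\,d(\cdot,p_x)^2 .
$$
Any accumulation point of $q_k(x)$ would minimize $\Psi_x$, so $q_k(x)$ tends to infinity. In non-positive curvature, this minimizer is a $1$-Lipschitz function of the base point \cite[Section 2.2]{Bac}. Hence, for all $k$,
\begin{equation}\label{eq:bounded}
d\big(q_k(\gamma x),\gamma\,q_k(x)\big)\le d(p_{\gamma x},\gamma\,p_x).
\end{equation}
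Embed $\mathcal S_x$ in the compact space of non-zero positive semi-definite forms up to scale. Along a subsequence, the families $x\mapsto\delta_{q_k(x)}$ have a weak-$*$ limit, which is carried by degenerate forms. Let $\lambda_x$ be the law of the null space under this limit. For given $\gamma$, pass to a further subsequence along which the joint laws of $q_k(\gamma x)$ and $\gamma\,q_k(x)$ converge. By (\ref{eq:bounded}), the limit is carried by pairs of forms with the same null space. Thus $\lambda_x$ is equivariant, contrary to hypothesis.

So $\Psi_x$ has a minimum. Let $\mathcal B_x\subset\End(T_xN)$ be the algebra generated by the operators $q^{-1}q'$, where $q$ and $q'$ are minimizers. These algebras form an equivariant family. Fix one minimizer $T^\top T$ and identify $T_xN$ with $\R^n$ by $T$. Then $\mathcal B_x$ is generated by $1$ and finitely many traceless symmetric matrices $A_i$ such that $e^{2A_i}$ is a minimizer. The function $\Psi_x$ is constant on the segment between two minimizers, so $b_x(T,A_i)=0$. This means that
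\begin{equation}\label{eq:commute}
[A_i,\nabla^2\Lambda_\eta(y)]=0
\end{equation}
for $P_x$-almost all $\eta$ and all $y$.

If $\mathcal B_x=\R$, then the minimizer is unique, and its rotation invariant measure on lines is an equivariant family. If $\mathcal B_x\ne\R$ is commutative, then the uniform measure on its common eigenspaces is such a family. So $\mathcal B_x$ is not commutative. The sum of the images of its commutators is then a non-zero equivariant subspace, and must be all of $\R^n$.

Let $c$ be the third derivative of $\Lambda_\eta$ at some point, a symmetric trilinear form. By (\ref{eq:commute}), $A_i$ may be moved from any argument of $c$ to any other. Hence the kernel $\{u:c(u,\cdot,\cdot)=0\}$ is invariant under $\mathcal B_x$, and
$$
c(A_iA_ju,v,v')=c(u,A_iv,A_jv')=c(A_jA_iu,v,v').
$$
So $\mathcal B_x$ acts commutatively modulo this kernel, and the kernel contains the image of every commutator. Therefore $c=0$, and $\Lambda_\eta$ is a polynomial of degree at most two.

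It follows that $e^{-|z|^2/2}\eta$ is a Gaussian measure, possibly degenerate. Thus $\eta=e^{Q}\Leb_V$ for an affine subspace $V$ and a polynomial $Q$ on $V$. A dilation multiplies the distance from $0$ to $V$ by a non-trivial constant. Since $P_x$ is dilation invariant, this distance vanishes almost surely. For the same reason the linear and quadratic parts of $Q$ vanish. So $\eta=\Leb_V$ with $V$ linear. If $V\in\Gr(T_xN)$ with positive probability, then its conditional law is an equivariant family. Hence $V=0$ or $V=T_xN$.
\end{proof}

\section{The Atomic and the Uniform Scales}
It remains to treat the two tangent measures that survive Proposition~\ref{prop:flat}. Neither has a preferred direction. We find directions at other scales: inside the cluster in the first case, and in the oscillation of the density in the second.

\begin{prop}\label{prop:atomic}
Suppose that $\nu$ has no atoms and that $P_x(\{\delta_0\})>0$ almost everywhere. Then alternative (3) holds.
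\end{prop}
\begin{proof}
Let $\sigma$ be the restriction of $\nu$ to a coordinate ball. Given $(x,s)$, choose $y$ at random from the normalized restriction of $\sigma$ to $B(x,e^{-s})$. Almost surely $y\ne x$; let $\ell$ be the line spanned by $y-x$. After passing to a subsequence of $L_j$, the averaged laws of $(x,\eta_{x,s},\ell)$ converge for each coordinate ball. Disintegrate the limit over $x$, restrict it to the event $\eta=\delta_0$, and let $\lambda_x$ be the resulting measure on lines. Its mass is $P_x(\{\delta_0\})$. It suffices to check that $\lambda_x$ has properties (2) and (3) of Proposition~\ref{prop:natural}, and then to normalize.

If $\sigma$ is replaced by $f\sigma$, then by the differentiation theorem the law of $y$ changes by $o(1)$ in total variation. This gives (2).

Let $\phi$ be a diffeomorphism. The line spanned by $\phi(y)-\phi(x)$ is uniformly asymptotic to $D_x\phi(\ell)$. The only other change is that $y$ is drawn from $\phi^{-1}B(\phi(x),e^{-s})$. For some fixed $R\ge1$ and all large $s$, this set lies between $B(x,e^{-s}/R)$ and $B(x,Re^{-s})$. So the two laws of $y$ differ in total variation by at most $\epsilon(\eta_{x,s})$, where $\epsilon$ is a bounded continuous function on $\RR$ with $\epsilon(\delta_0)=0$. For instance, a large multiple of $\int\min(1,|z|)\,w\,d\eta\big/\int w\,d\eta$ will do. In the limit, the integrals of a bounded continuous function $F(x,\eta,\ell)$ against the two laws differ by at most
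$$
\iint\epsilon(\eta)\sup_\ell|F(x,\eta,\ell)|\,dP_x(\eta)\,d\sigma(x).
$$
By dominated convergence, the two limits agree on the event $\eta=\delta_0$. This gives (3).
\end{proof}

For the second case we use the microlocal defect measures of Tartar and G\'erard \cite{Ta,Ge}. Suppose that $u_j\to0$ weakly in $L^2(\R^n)$, with supports in a fixed compact set. Along a subsequence there is a measure $\Theta$ on the cosphere bundle such that
$$
\langle Pu_j,u_j\rangle\longrightarrow\int p\,d\Theta
$$
for every pseudodifferential operator $P$ of order zero with principal symbol $p$. The projection of $\Theta$ to $\R^n$ is the weak limit of $|u_j|^2dz$. Principal symbols are invariantly defined, so $\Theta$ is natural under diffeomorphisms when the $u_j$ are regarded as half-densities.

\begin{prop}\label{prop:uniform}
Suppose that $\nu$ is singular and that $P_x(\{\Leb\})=1$ almost everywhere. Then alternative (3) holds.
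\end{prop}
\begin{proof}
There is a sequence $s_j\to\infty$ such that $\eta_{x,s_j}\to\Leb$ in measure on each coordinate ball. Fix a smooth probability density $\varphi$ with compact support, and let $\varphi_j(z)=e^{ns_j}\varphi(e^{s_j}z)$. For the restriction $\sigma$ of $\nu$ to a coordinate ball, put
$$
u_j^\sigma=(\sigma*\varphi_j)^{1/2}.
$$
Then $|u_j^\sigma|^2dz\to\sigma$. Since $\sigma$ is singular, there are open sets of arbitrarily small volume outside which $u_j^\sigma\to0$ in $L^2$. By the Cauchy--Schwarz inequality, $u_j^\sigma\to0$ weakly. Pass to a subsequence along which a defect measure $\Theta^\sigma$ exists for each ball. Disintegrate it over $\sigma$, and send each covector to its kernel. This gives probability measures $\lambda_x$ on hyperplanes. We again check properties (2) and (3).

If $f\ge0$ is continuous, then $u_j^{f\sigma}-\sqrt f\,u_j^\sigma\to0$ in $L^2$, so $\Theta^{f\sigma}=f\Theta^\sigma$. This extends to all $0\le f\in L^1(\sigma)$, because
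$$
\|u_j^{f\sigma}-u_j^{f'\sigma}\|_2^2\le\|f-f'\|_{L^1(\sigma)} .
$$

Let $\phi$ be a diffeomorphism, and compare the densities
$$
p_j=\sigma*\varphi_j,\qquad p_j'=|\det D\phi|\cdot\big((\phi_*\sigma)*\varphi_j\big)\circ\phi .
$$
At a point $z$ with $\varphi_j(z-x)>0$, the ratio $p_j'(z)/p_j(z)$ is a ratio of two integrals against $\eta_{x,s_j}$. The integrands are supported in a fixed ball. Up to errors tending uniformly to zero, they are translates of $|\det D_x\phi|\,\varphi(-D_x\phi\,\cdot)$ and of $\varphi(-\,\cdot)$, and both of these have Lebesgue integral one. So the ratio is close to one when $\eta_{x,s_j}$ is close to $\Leb$. By bounded convergence,
$$
\int(p_j-p_j')_+\,dz=\iint\Big(1-\frac{p_j'(z)}{p_j(z)}\Big)_+\varphi_j(z-x)\,dz\,d\sigma(x)\longrightarrow0 .
$$
The two densities have the same integral, so $\|p_j-p_j'\|_1\to0$. Hence $u_j^{\phi_*\sigma}$ differs by $o(1)$ in $L^2$ from the image under $\phi$ of the half-density $u_j^\sigma$. Therefore $\Theta^{\phi_*\sigma}=\phi_*\Theta^\sigma$.
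\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose that (1), (2) and (3) all fail. By ergodicity, $\nu$ is singular and has no atoms. By Proposition~\ref{prop:flat}, $P_x$ is carried by $\{\delta_0,\Leb\}$. The function $P_x(\{\delta_0\})$ is invariant, and hence constant. If it is positive, Proposition~\ref{prop:atomic} gives (3). If it is zero, Proposition~\ref{prop:uniform} gives (3).
\end{proof}

\section{The Exceptional Set}
In this section we assume the hypotheses of Theorem~\ref{thm:main}(2). Then $(\M,J_t)$ is the moduli space of regularly stable bundles for the complexification of $K$, and its complex dimension $d$ is at least six. We use the following known facts.
\begin{enumerate}
\item[(a)] The manifold $\M$ is simply connected \cite{BMP}. It is the complement of a subvariety of codimension at least two in a normal projective variety. Its algebraic Picard group has rank one, and it has no non-zero holomorphic vector field \cite{Fa,LS}.
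\item[(b)] The Hodge metric is K\"ahler. Its Ricci form is $c\,\omega+i\partial\bar\partial F$ for a constant $c>0$ and a smooth function $F$ \cite{Hi,ADW}.
\item[(c)] The tensor $\theta$ is the contraction of $\omega$ with a holomorphic symmetric bivector. This bivector is non-zero when the Kodaira--Spencer class of the family is non-zero \cite{Hi,ADW,Fa}.
\end{enumerate}
Let $\nabla=\nabla^t$ be the Levi-Civita connection of $\langle\ ,\ \rangle_t$. By (c),
\begin{equation}\label{eq:hol}
\nabla^{0,1}\theta=0,\qquad\nabla^{1,0}\bar\theta=0 .
\end{equation}
The plan is to show that the algebras $\A_x$ are parallel, and that the holonomy is too large for this to happen unless $\A_x=\R$.

\subsection{The Holonomy}
\begin{prop}\label{prop:holonomy}
The local holonomy group of $\langle\ ,\ \rangle_t$ at every point is $\operatorname U(d)$.
\end{prop}
\begin{proof}
The metric is analytic and $\M$ is simply connected, so the local holonomy group equals the full one. If this group is reducible, then $T\M=E_1\oplus E_2$ with $E_1$ and $E_2$ non-zero, parallel and complex. The projections are holomorphic, and so they are algebraic by (a). The splitting induces
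$$
H^1(\M,\Omega^1)=H^1(\M,E_1^*)\oplus H^1(\M,E_2^*).
$$
The metric is locally a product. Hence $\omega=\omega_1+\omega_2$, and both $[\omega_i]$ and $c_1(E_i)$ lie in the $i$-th summand (compare \cite{Be}). By (b), $c_1(E_i)$ is a positive multiple of $[\omega_i]$. By (a), there is a complete curve in $\M$ through any point in any direction, so $[\omega_i]\ne0$. Thus $c_1(E_1)$ and $c_1(E_2)$ are linearly independent, which contradicts (a).

So the holonomy is irreducible. By the theorem of Berger and Simons \cite[Chapter 10]{Bes}, it is $\operatorname U(d)$ unless the metric is Ricci flat or locally symmetric. The Ricci form has positive integral on a complete curve, which excludes the first case. In the second case the local transvections give holomorphic Killing fields. These extend to $\M$ by analyticity and simple connectivity, which contradicts (a).
\end{proof}

\subsection{Invariant Tensors}
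For each $t$, grade complex tensors by \emph{weight}, giving weight $1$ to forms of type $(1,0)$ and weight $-1$ to forms of type $(0,1)$. The operators $\theta$ and $\bar\theta$ act on tensors as derivations. They change the weight by $-2$ and $2$, and they are adjoint to each other. Differentiation in $t$ at a fixed point of $\M$ splits as
$$
\partial_t=D_t+\theta,\qquad\partial_{\bar t}=D_{\bar t}+\bar\theta,
$$
where $D$ is unitary and preserves the weight. Since $\partial_t$ and $\partial_{\bar t}$ commute, $[D_t,D_{\bar t}]=-[\theta,\bar\theta]$.

\begin{prop}\label{prop:parallel}
Let $\M'\subset\M$ be an invariant open set of full measure. Let $\Pi$ be a smooth, real, $\Gamma$-invariant tensor field on $\M'$ which has weight zero for every $t$, and whose norm is independent of $x$ and $t$. Then $\nabla^t\Pi$ is independent of $t$. Moreover, for every Higgs operator $A$ and every vector $v$,
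$$
\nabla_{Av}\Pi=0,\qquad A\cdot\nabla_v\Pi=0 .
$$
\end{prop}
\begin{proof}
Put $\beta=\nabla^{0,1}\Pi$, a tensor of weight $-1$, so that $\nabla\Pi=\beta+\bar\beta$. Since $\Pi$ does not depend on $t$, we have $\theta\Pi=0$. Differentiating this with the help of (\ref{eq:hol}) shows that $\theta$ annihilates $\beta$ in the slots of $\Pi$. It also annihilates the remaining slot, which has type $(0,1)$. So $\theta\beta=0$.

The $\bar t$-derivative of the metric is given by $\bar\theta$. By Koszul's formula, $\partial_{\bar t}\nabla$ is a linear combination of permutations of $\nabla\bar\theta$, which has weight $1$ by (\ref{eq:hol}). So $\partial_{\bar t}(\beta+\bar\beta)$ has weight $1$. Its component of weight $-1$ is $D_{\bar t}\beta$, which must vanish. It follows that
$$
\partial_t\partial_{\bar t}|\beta|^2=|D_t\beta|^2+|\bar\theta\beta|^2 .
$$
Hence $u(t,x)=\log(1+|\beta|^2)$ satisfies
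\begin{equation}\label{eq:sub}
\partial_t\partial_{\bar t}u\ge\frac{|D_t\beta|^2+|\bar\theta\beta|^2}{(1+|\beta|^2)^2}.
\end{equation}

We next bound the growth of $u$. Fix a conformal metric on the Riemann surface $X_0$ over $0\in\D$. For $x=[\rho]$, let $d_\rho$ be the flat connection on the adjoint bundle, and let $\lambda(x)>0$ be the least eigenvalue of $d_\rho^*d_\rho$ on sections. Holomorphic maps into Teichm\"uller space do not increase distances. So there is a marking-preserving quasiconformal map $X_0\to X_t$ of dilatation $k$, with $\log k\le c\,d(0,t)$. The squared $L^2$ norms of a $1$-form on $X_0$ and on $X_t$ then agree up to a factor $k$.

Use Kuranishi coordinates at $x$. To a small $X_0$-harmonic form $a$ they assign the flat connection $d_\rho+a-\frac12d_\rho^*G[a\wedge a]+O(|a|^3)$, where $G$ is the Green operator. The Hodge norm at the point $a$ of the coordinate vector $\alpha$ is the infimum, over sections $\xi$, of the $L^2(X_t)$ norm of
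$$
(\alpha+d_\rho\xi)+\big([a,\xi]-d_\rho^*G[a\wedge\alpha]\big)+O(|a|^2).
$$
The supremum norm of a harmonic form is bounded by a multiple of its $L^2$ norm, uniformly in $\rho$. Therefore the second term is at most $c\,\lambda^{-1/2}|a|$ times the first in $L^2(X_0)$, and at most $c\,k\lambda^{-1/2}|a|$ times the first in $L^2(X_t)$. This bounds the first derivatives of $\langle\ ,\ \rangle_t$ at $a=0$. So the Christoffel symbols of $\nabla^t$ and of $\nabla^0$ at $x$ are bounded by a multiple of $\lambda^{-1/2}$ times a power of $k$. Since $\Pi$ is bounded, we obtain
\begin{equation}\label{eq:growth}
|u(t,x)-u(0,x)|\le c\,\big(1+d(0,t)+|\log\lambda(x)|\big).
\end{equation}

The function $\lambda$ is comparable to the semi-algebraic function
$$
\min_{|v|=1}\sum_i|\operatorname{Ad}\rho(a_i)v-v|^2,
$$
where the $a_i$ generate $\pi_1(S)$. The measure $\mu$ is finite and has a semi-algebraic density. By \cite{CLR}, $\mu\{\lambda<\epsilon\}$ is therefore bounded by a positive power of $\epsilon$ as $\epsilon\to0$. So $\log\lambda\in L^1(\mu)$, and
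$$
U(t)=\int\big(u(t,x)-u(0,x)\big)\,d\mu(x)
$$
is a continuous subharmonic function on $\D$.

For $\gamma\in\pi_1(B)$, the difference $U(\gamma t)-U(t)$ is the integral of the integrable coboundary $u(t,\gamma^{-1}x)-u(t,x)$. It vanishes, as one sees by truncating $u$. So $U$ descends to $B$. Near a puncture with local coordinate $q$, (\ref{eq:growth}) gives $U=O(\log\log|q|^{-1})$. Hence $U$ extends subharmonically to the compactification of $B$, and is constant.

By (\ref{eq:sub}), $D_t\beta=0$ and $\bar\theta\beta=0$ almost everywhere, and hence everywhere. Thus $\beta$ is independent of $t$. The contributions to $\bar\theta\beta$ from the slot of differentiation and from the slots of $\Pi$ have different types in the former slot, so they vanish separately. The same was shown above for $\theta\beta$. Adding the complex conjugate statements completes the proof.
\end{proof}

\begin{prop}\label{prop:proper}
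The set $\E$ is not all of $\M$.
\end{prop}
\begin{proof}
Let $V_x$ be the common kernel of the Higgs operators at all points of $\D$. Let $\M'$ be the set where the dimensions of $V_x$ and of $\A_x$ are minimal. It is the complement of a proper invariant analytic subset, and $V$ and $\A$ are vector bundles over it.

For every $t$, the orthogonal complement of $V_x$ is the sum $W_x$ of the images of all Higgs operators. For $v\in V_x$, the vector $J_tv$ is independent of $t$. It lies in $V_x$, because $J_t$ anticommutes with the Higgs operators at $t$. So Proposition~\ref{prop:parallel} applies to the projection $\Pi$ onto $V$ along $W$. The endomorphism $\nabla_v\Pi$ commutes with all Higgs operators, and so preserves $V$ and $W$. As the derivative of a projection, it also maps each of them into the other. Hence $\Pi$ is parallel. By Proposition~\ref{prop:holonomy}, $V=0$ or $V=T\M$. The family is not isotrivial, so (c) excludes the second case. Thus $W=T\M$ over $\M'$.

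The algebra $\A_x$ is closed under the adjoint for $\omega$, and on $\A_x$ this agrees with the adjoint for each Hodge metric. So the orthogonal projection $\Pi'$ of $\End(T_x\M)$ onto $\A_x$ is the projection defined by the form $\tr(ab)$, and is independent of $t$. It has weight zero for every $t$. Since $W=T\M$, Proposition~\ref{prop:parallel} shows that $\Pi'$ is parallel.

Therefore $\A_x$ is a self-adjoint real subalgebra of
$$
\mathfrak{gl}(d,\C)=\R\oplus\R J_t\oplus\mathfrak{su}(d)\oplus J_t\,\mathfrak{su}(d)
$$
which is normalized by $\operatorname U(d)$. So it is a sum of some of these four pieces. As $d\ge3$, each of the last two generates the whole algebra. If $\A_x\ne\R$, it follows that $J_t\in\A_x$, and this holds for every $t$. Then $J_t$ both commutes and anticommutes with its derivatives, so all Higgs operators vanish at $x$. This contradicts $V_x=0$. Hence $\M'$ is disjoint from $\E$.
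\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
Part (2) is Proposition~\ref{prop:proper}. For part (1), let $\nu$ be an ergodic invariant probability measure on $\M\setminus\E$; in particular $\E\ne\M$. We apply Theorem~\ref{thm:general}.

If $\nu$ is carried by one orbit, then by invariance the orbit is finite and $\nu$ is uniform on it. If alternative (3) holds, then
$$
\hat\nu=\int\lambda_x\,d\nu(x)
$$
is an invariant measure on $\Gr(T\M)$ which projects to $\nu$, contrary to Proposition~\ref{prop:grass}. In the remaining case $\nu=f\mu$ with $f$ invariant. Proposition~\ref{prop:density}, applied to the truncations of $f$, gives $\nu=\mu$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
We first show that there are only countably many finite orbits outside $\E$. Suppose that $x$ is a non-isolated fixed point of a subgroup $\Gamma'$ of finite index. Then $\Gamma'$ fixes a line in $T_x\M$. The $\Gamma$-orbit of this line is finite, so $x\in\E$ by Proposition~\ref{prop:grass}. Since $\Gamma$ is finitely generated, it has only countably many subgroups of finite index, and the claim follows.

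Let $\nu$ be a vague limit of the uniform measures $\nu_j$ on distinct finite orbits. It is invariant. By the claim, Theorem~\ref{thm:main} and ergodic decomposition, it suffices to show that $\nu(\mathcal O)=0$ for every finite orbit $\mathcal O$ outside $\E$. The action lifts to the real blow-up of $\M$ along $\mathcal O$, and so do all but at most one of the $\nu_j$. A vague limit of these lifts restricts to an invariant measure of mass $\nu(\mathcal O)$ on the lines in $T\M|_{\mathcal O}$. By Proposition~\ref{prop:grass}, this mass is zero.
\end{proof}

\end{document}
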